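\documentclass[11pt,reqno]{amsproc}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\allowdisplaybreaks

\begin{document}

\title{Anomalous critical growth in explosive percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study random graph processes in which each endpoint of a new edge is taken from the smallest of several randomly sampled components. This family contains two standard models of explosive percolation: the adjacent-edge rule of D'Souza and Mitzenmacher, and the rule of da Costa, Dorogovtsev, Goltsev and Mendes. We prove that at time $t_c+\eps$ the giant component holds a fraction of the vertices between $c\eps^{\beta_+}$ and $C\eps^{\beta_-}$, where $0<\beta_-\le\beta_+<1$. The transition is therefore H\"older continuous, has infinite slope, and lies outside the Erd\H{o}s--R\'enyi universality class. The exponent $\beta_+$ tends to zero as the number of samples grows.

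As in Kim's work on blowup in shell models, we regard the transition as a wave travelling through the logarithmic size scales, and we remove the scaling symmetries by modulation. A Lyapunov function for the modulated dynamics shows that the mass flux carried by the wave grows like a power of its scale. The proof uses no numerical computation.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

In the Erd\H{o}s--R\'enyi process, uniformly random edges are added one by one to a graph on $n$ vertices. A giant component appears after about $n/2$ steps, and $\eps n$ steps later it holds about $4\eps n$ vertices. An Achlioptas process introduces a limited amount of choice: several random vertices are offered at each step, and a rule decides which of them to join. Simulations in \cite{ADS09} showed that rules favouring small components can make the giant emerge so abruptly that the transition looks discontinuous. This phenomenon is called explosive percolation.

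We consider the following rules. Fix integers $1\le a\le b$ and put $\kappa=a+b$. Start from $n$ isolated vertices. In one step of the \emph{$(a,b)$-rule}, sample $\kappa$ vertices independently and uniformly. Among the first $a$, select one whose component is smallest. Do the same among the last $b$, and join the two selected vertices. Equivalently, apply the product rule or the sum rule to the $ab$ possible edges between the two groups. The $(1,1)$-rule is the Erd\H{o}s--R\'enyi process. The $(1,2)$-rule is the adjacent-edge rule of D'Souza and Mitzenmacher \cite{DM10}. The $(2,2)$-rule, and more generally the $(m,m)$-rule, was introduced by da Costa, Dorogovtsev, Goltsev and Mendes \cite{dC10,dC14}.

The rigorous theory of Achlioptas processes is most complete for bounded-size rules, which treat all components above a fixed size alike. Spencer and Wormald \cite{SW07} located their phase transition, and the behaviour near it was analysed in \cite{JS12,BBW14,RW17}. Every such rule has the Erd\H{o}s--R\'enyi exponents \cite{RW17}. The giant grows linearly, the susceptibility diverges like $(t_c-t)^{-1}$, and at the critical time the fraction of vertices in components larger than $x$ is of order $x^{-1/2}$.

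The explosive rules are not of bounded size, and much less is known about them. Riordan and Warnke \cite{RW11,RW12} proved that their transitions are nevertheless continuous. They also described the subcritical phase \cite{RW15} and proved convergence to a system of rate equations for a class of rules that includes ours \cite{RW16}. These results do not give the order of growth of the giant.

The physics literature predicts new universality classes \cite{dC10,GCBSP11,dC14}. For the $(2,2)$-rule, a scaling ansatz and numerical work give a giant of relative size $(t-t_c)^{\beta}$ with $\beta\approx0.0555$, and a susceptibility exponent close to $1.111$ \cite{dC10,dC14}. To our knowledge, even the two qualitative parts of this prediction have been open: that the growth of the giant is faster than linear, and that it is bounded by some positive power of $t-t_c$. We prove both, for every $(a,b)$-rule other than the Erd\H{o}s--R\'enyi process.

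\subsection{Main result}

Let $P_k(t)$ be the limit in probability, as $n\to\infty$, of the fraction of vertices lying in components of size $k$ after $\lfloor tn\rfloor$ steps. Put
\[
G(t,x)=1-\sum_{k\le x}P_k(t)\quad(x\ge0),\qquad
\rho(t)=\lim_{x\to\infty}G(t,x),\qquad
\chi(t)=\int_0^\infty G(t,x)\dd x .
\]
The limits $P_k(t)$ exist, and $\rho(t)$ is the limit in probability of the fraction of vertices in the largest component; see Proposition \ref{prop:limit}. When $\rho(t)=0$, the quantity $\chi(t)=\sum_k kP_k(t)$ is the susceptibility. Define
\[
t_c=\sup\{t\ge0:\chi(t)<\infty\}.
\]
Throughout, $c$ and $C$ denote positive constants that depend only on $a$ and $b$.

\begin{theorem}\label{thm:main}
Let $1\le a\le b$ and $b\ge2$. Then $0<t_c<\infty$ and $\rho=0$ on $[0,t_c]$. Set
\[
\beta_+=\frac{1600}{1600+a+b}<1 .
\]
There is $\beta_-\in(0,\beta_+)$, depending only on $a$ and $b$, such that the following hold.
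\begin{itemize}
\item[(i)] For $0<\eps\le1$,
\[
c\,\eps^{\beta_+}\le\rho(t_c+\eps)\le C\eps^{\beta_-}.
\]
\item[(ii)] For $0<\eps\le t_c$,
\[
c\,\eps^{-1/(1-\beta_-)}\le\chi(t_c-\eps)\le C\eps^{-1600}.
\]
\item[(iii)] We have $G(t_c,x)\le Cx^{-\beta_-}$ for all $x>0$, and
\[
\limsup_{x\to\infty}x^{1/\kappa}G(t_c,x)=\infty .
\]
\end{itemize}
\end{theorem}

Since $\kappa\ge3$, each of (i), (ii) and (iii) excludes the corresponding Erd\H{o}s--R\'enyi exponent. Part (i) also shows that a finite number of choices can produce growth at least as fast as $(t-t_c)^\beta$, for any prescribed $\beta>0$.

\begin{remark}
The numerical constants have not been optimised. We prove two-sided power-law bounds, but not that exact critical exponents exist. Our argument uses the independence of the two endpoints of the new edge, so it does not cover the product rule for two disjoint edges considered in \cite{ADS09}.
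\end{remark}

\subsection{Renormalization}
\label{subsec:renorm}

At time $t$, let $X$ be a random variable in $\{1,2,\dots\}\cup\{\infty\}$ with $\PP(X>x)=G(t,x)$. Let $Y$ and $Y'$ be independent, with
\[
\PP(Y>x)=G(t,x)^a,\qquad \PP(Y'>x)=G(t,x)^b .
\]
They are the sizes of the two components about to be joined. The rate equations of the process can be written as
\begin{equation}\label{eq:G}
\partial_tG=J,\qquad
J(t,x)=\EE\bigl[Y\one_{\{Y\le x<Y+Y'\}}+Y'\one_{\{Y'\le x<Y+Y'\}}\bigr].
\end{equation}
Thus $J(t,x)\ge0$ is the flux of mass across the size $x$.

If we forget that sizes are integers and that $G\le1$, then \eqref{eq:G} is invariant under the two-parameter group
\begin{equation}\label{eq:symmetry}
G(t,x)\longmapsto \mu\,G(\mu^{\kappa-1}\ell\,t,\;x/\ell)\qquad(\mu,\ell>0).
\end{equation}
The scaling ansatz of \cite{dC14} is a solution of the form
\[
G(t,x)=\ell(t)^{-q}g\bigl(x/\ell(t)\bigr),\qquad \ell(t)=(t_c-t)^{-1/(1-(\kappa-1)q)} .
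\]
In the variables $\log x$ and $-\log(t_c-t)$ this is a travelling wave. It leaves behind a wake $G(t_c,x)\approx x^{-q}$, and it predicts $\beta=q/(1-(\kappa-1)q)$. The flux at the front of the wave is of order $\ell^{1-\kappa q}$. Hence $\beta<1$ exactly when this flux grows as the wave advances. The symmetries do not determine $q$. Constant flux, $q=1/\kappa$, is what the classical scaling theory of gelation would suggest \cite{HEZ83}; see \cite{EF23} for a non-rigorous analysis of its failure in coagulation equations.

We factor out \eqref{eq:symmetry} by modulation. For $t<t_c$ and $j\in\{a,b\}$, define
\begin{equation}\label{eq:parameters}
A_j=\int_0^\infty G^j\dd x,\qquad r_j=\frac{2}{A_j}\int_0^\infty xG^j\dd x .
\end{equation}
So $A_a=\EE Y$ and $r_a=\EE Y^2/\EE Y$, and likewise for $Y'$. The renormalized time and the modulated profile are
\begin{equation}\label{eq:modulated}
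\sigma=\log A_a,\qquad \Omega(\sigma,y)=\frac{r_a}{A_a}\,G(t,r_ay)^a .
\end{equation}
The profile satisfies the two normalization conditions $\int\Omega\dd y=1$ and $\int y\Omega\dd y=\frac12$. It obeys an autonomous equation, given in \eqref{eq:Omega} below, for which travelling waves are stationary solutions.

\subsection{Proof sketch}

We share the travelling-wave viewpoint of Kim's proof of blowup in the GOY and Sabra shell models \cite{Kim26}, which builds on the renormalization picture of \cite{DG98,M12}. There, a singularity is treated as a wave moving through the scales. The directions generated by symmetries are removed by modulation, the modulated dynamics are estimated, and the singularity is reconstructed from the modulation parameters.

In \cite{Kim26}, the estimate is a computer-assisted contraction near a particular wave. Here the initial condition is prescribed, and it need not be close to any wave. We therefore use a Lyapunov function that is valid along the whole modulated orbit. It controls the modulation parameters without requiring the profile to converge.

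The central quantity is
\begin{equation}\label{eq:F}
\cF=\frac{A_aA_b\,r_a}{(3r_a+r_b)^2}.
\end{equation}
It is comparable to $(\int J\dd x)^2/\int xJ\dd x$, so it measures the flux at the front. For the Erd\H{o}s--R\'enyi process it is constant, and it is a multiple of the ratio of moments that determines the slope of the giant in \cite{JS12}. In Section \ref{sec:modulated} we show that $\cF$ is nondecreasing for every $(a,b)$-rule. We then show that, if $b\ge2$, it grows exponentially in $\sigma$. For $a\ge2$, this requires adding to $\log\cF$ a bounded functional of $\Omega$.

Two further estimates connect this growth to the giant component. In Section \ref{sec:subsolution}, a front that doubles its scale at each step shows that a mass $\theta$ in components larger than $L$ produces a giant within a time $C/(L\theta^{\kappa-1})$. This is a version, for the rate equations, of the sprinkling argument in \cite{RW11,RW12}. In Section \ref{sec:wake}, we show that the wave leaves a fixed fraction of its mass behind at every scale. This is a scale-invariant refinement of the continuity argument in those papers, where the mass left behind is bounded below only by a quantity exponentially small in a power of $1/\theta$. Section \ref{sec:reconstruction} returns to the original variables and completes the proof.

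\section{The rate equations and a travelling subsolution}
\label{sec:subsolution}

From now on, $1\le a\le b$ and $b\ge2$.

\subsection{The scaling limit}

Consider the system
\begin{equation}\label{eq:P}
\dot P_k=k\bigl[\PP(Y+Y'=k)-\PP(Y=k)-\PP(Y'=k)\bigr],\qquad P_k(0)=\one_{\{k=1\}},
\end{equation}
where $Y$ and $Y'$ are defined from $(P_k)$ as in Subsection \ref{subsec:renorm}. Summing over $k\le x$ gives \eqref{eq:G}. The right-hand side of \eqref{eq:P} is a polynomial in $P_1,\dots,P_k$. It is nonnegative when $P_k=0$, and $J\ge0$. So for each $K$ the simplex $\{P_k\ge0,\ \sum_{k\le K}P_k\le1\}$ is invariant, and \eqref{eq:P} has a unique global solution. The functions $G$, $\rho$ and $\chi$ are nondecreasing in $t$.

The next statement is known; see also \cite{RW16}.

\begin{proposition}\label{prop:limit}
Fix $t\ge0$, and run the $(a,b)$-rule for $\lfloor tn\rfloor$ steps. As $n\to\infty$, the fraction of vertices in components of size $k$ converges in probability to $P_k(t)$. The fraction of vertices in the largest component converges in probability to $\rho(t)$.
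\end{proposition}

\begin{proof}
Let $N_k$ count the vertices in components of size $k$. In one step, $N_k$ changes by at most $2k$. Its conditional expected change is the right-hand side of \eqref{eq:P}, evaluated at $(N_1/n,\dots,N_k/n)$, up to an error $O_k(1/n)$. The first assertion follows from the differential equation method \cite{W95}.

For the second we use the following theorem of Riordan and Warnke \cite{RW12}. Consider a rule based on $\kappa$ random vertices which is \emph{merging}: any two distinct components with at least $\eps n$ vertices each are joined in the next step with probability at least $\eps^\kappa$. If $N_k/n$ converges in probability to a deterministic limit $P_k(t)$ for all $k$ and $t$, then the fraction of vertices in the largest component converges in probability to $1-\sum_kP_k(t)$.

The $(a,b)$-rule is merging, because two components are joined whenever the first $a$ samples lie in one and the last $b$ lie in the other.
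\end{proof}

The rest of the paper concerns only \eqref{eq:G} and \eqref{eq:P}.

\subsection{A front that doubles its scale}

Put $C_0=3\cdot2^\kappa$.

\begin{lemma}[Travelling subsolution]\label{lem:doubling}
Let $t_0\ge0$ and $L>0$, and suppose that $\theta:=G(t_0,L)>0$. Then
\[
\rho\Bigl(t_0+\frac{C_0}{L\theta^{\kappa-1}}\Bigr)\ge\frac\theta2 .
\]
\end{lemma}

\begin{proof}
Set $\theta_0=\theta$ and, for $i\ge0$,
\[
L_i=2^iL,\qquad \theta_{i+1}=(1-e^{-i-2})\theta_i,\qquad
t_{i+1}=t_i+\frac{i+2}{L_i\theta_i^{\kappa-1}} .
\]
We prove by induction that $G(t_i,L_i)\ge\theta_i$. Assume this for some $i$. For $t\ge t_i$, write $g=G(t,L_i)\ge\theta_i$ and $h=G(t,2L_i)$. In \eqref{eq:G} at $x=2L_i$, keep only the event $\{L_i<Y\le2L_i,\ Y'>L_i\}$. This gives
\[
\dot h\ge L_i(g^a-h^a)g^b\ge L_ig^{\kappa-1}(g-h)\ge L_i\theta_i^{\kappa-1}(\theta_i-h).
\]
Hence $h(t_{i+1})\ge(1-e^{-i-2})\theta_i$, which closes the induction.

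Since $\sum_ie^{-i-2}<\frac12$, we have $\theta_i\ge\theta/2$ for all $i$. Since $\sum_i(i+2)2^{-i}=6$, all the times $t_i$ are at most $t_*:=t_0+C_0/(L\theta^{\kappa-1})$. Therefore $G(t_*,L_i)\ge\theta/2$ for every $i$, and we let $i\to\infty$.
\end{proof}

\subsection{The subcritical phase}

For $K>0$, write $Y_K=\min\{Y,K\}$, and define $Y'_K$ and $X_K$ in the same way. The set $\{x\in[0,K]:Y\le x<Y+Y'\}$ is empty unless $Y\le K$. It has length at most $Y'_K$ and lies in $[0,Y_K+Y'_K]$. So for $p\ge1$,
\begin{equation}\label{eq:truncated}
\int_0^Kx^{p-1}J\dd x\le2\,\EE\bigl[Y_KY'_K(Y_K+Y'_K)^{p-1}\bigr].
\end{equation}
For $p=1$ this reads
\begin{equation}\label{eq:truncated-one}
\int_0^KJ\dd x\le2\int_0^KG^a\dd x\int_0^KG^b\dd x .
\end{equation}

\begin{lemma}\label{lem:subcritical}
We have $\frac12\le t_c<\infty$, and $\chi(t)\to\infty$ as $t\to t_c-$. On $[0,t_c)$ we have $\rho=0$, and all moments of $X$ are locally bounded. Moreover,
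\begin{equation}\label{eq:activity-bound}
xG(t,x)^{\kappa-1}\le\frac{C_0}{t_c-t}\qquad(0\le t<t_c,\ x>0).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:truncated-one}, $\frac{\dd}{\dd t}\EE X_K\le2(\EE X_K)^2$, uniformly in $K$. As $\chi(0)=1$, this gives $t_c\ge\frac12$. It also shows that $\chi$ is unbounded as $t\to t_c-$ if $t_c<\infty$, since otherwise $\chi$ would stay finite beyond $t_c$.

If $\chi(t)<\infty$, then $\rho(t)=0$. Lemma \ref{lem:doubling} therefore gives $t_c\le t+C_0/(xG(t,x)^{\kappa-1})$ whenever $G(t,x)>0$. This proves $t_c<\infty$ and \eqref{eq:activity-bound}.

Finally, $Y$ and $Y'$ are stochastically smaller than $X$. So \eqref{eq:truncated} gives $\frac{\dd}{\dd t}\EE X_K^p\le C_p\,\chi\,\EE X_K^p$, and Gr\"onwall's inequality bounds all moments.
\end{proof}

In particular, integrals of $G^j$ against functions of polynomial growth may be differentiated under the integral sign on $[0,t_c)$.

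\section{The modulated dynamics}
\label{sec:modulated}

In this section $0\le t<t_c$. Our goal is the following estimate for the quantity \eqref{eq:F}.

\begin{theorem}\label{thm:flux}
The function $\cF$ is nondecreasing, $\cF(0)=\frac1{16}$, and
\[
\cF\ge c\,A_a^{1/784}.
\]
Moreover, $A_a\to\infty$ as $t\to t_c-$.
\end{theorem}

We will repeatedly use Chebyshev's association inequality. It says that two nondecreasing functions of one random variable are nonnegatively correlated. In particular, reweighting a distribution by a nonincreasing function lowers the mean of every nondecreasing function.

\subsection{Evolution of the modulation parameters}

Let $\widehat Y$ and $\widehat Y'$ be size-biased versions of $Y$ and $Y'$, so that $\EE\widehat Y=r_a$ and $\EE\widehat Y'=r_b$. Let $U$ be uniform on $[0,1]$, and take these three variables to be independent. The variable $U\widehat Y$ has density $G^a/A_a$.

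The first term of $J$ in \eqref{eq:G} is $A_aA_b$ times the density of $\widehat Y+U\widehat Y'$, and the second term is symmetric to it. Therefore
\begin{equation}\label{eq:chi-dot}
\dot\chi=\int_0^\infty J\dd x=2A_aA_b,
\end{equation}
and $J/(2A_aA_b)$ is the density of the variable
\begin{equation}\label{eq:Z}
Z=\begin{cases}
\widehat Y+U\widehat Y'&\text{with probability }\frac12,\\
\widehat Y'+U\widehat Y&\text{with probability }\frac12.
\end{cases}
\end{equation}
Its mean is
\[
z:=\EE Z=\tfrac34(r_a+r_b).
\]

We have $\dot P_1\ge-\kappa P_1$, so $P_1>0$. Hence $J>0$ and $G>0$ on $[1,2)$ for $t>0$. It follows that
\[
\alpha_j:=\frac{\dot A_j}{A_j}=\frac j{A_j}\int_0^\infty G^{j-1}J\dd x>0\qquad(t>0,\ j\in\{a,b\}).
\]
Since $A_b\le A_a$ and $\chi\to\infty$, \eqref{eq:chi-dot} forces $A_a\to\infty$ as $t\to t_c-$. Thus $\sigma=\log A_a$ is a change of time from $[0,t_c)$ onto $[0,\infty)$.

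Let $Z_j$ have density proportional to $G^{j-1}J$, and define the gap
\[
d_j=z-\EE Z_j .
\]
The weight $G^{j-1}$ is nonincreasing in $x$, so $d_j\ge0$. More generally, if $\phi$ is nondecreasing and $1$-Lipschitz, then $x-\phi(x)$ is nondecreasing, and so
\begin{equation}\label{eq:Lipschitz}
\EE\phi(Z)-\EE\phi(Z_j)\le d_j .
\end{equation}
The density $G^b/A_b$ is obtained from $G^a/A_a$ by the nonincreasing weight $G^{b-a}$. Hence
\[
R:=r_b/r_a\in(0,1].
\]

Differentiating \eqref{eq:parameters} gives $\frac{\dd}{\dd t}(A_jr_j)=2\dot A_j\,\EE Z_j$, that is, $\dot r_j=\alpha_j(2z-r_j-2d_j)$. Consequently,
\begin{equation}\label{eq:r-dot}
\frac{\dot r_a}{r_a}=\alpha_a\Bigl(\frac{1+3R}2-\frac{2d_a}{r_a}\Bigr),\qquad
\frac{\dot r_b}{r_b}\le\alpha_b\,\frac{3+R}{2R}.
\end{equation}

Let $\Pi$ be the density of $Z_a/r_a$. Since $\partial_\sigma(G^a/A_a)$ is the density of $Z_a$ minus $G^a/A_a$, the profile \eqref{eq:modulated} satisfies
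\begin{equation}\label{eq:Omega}
\partial_\sigma\Omega=\Pi-\Omega+v\,\partial_y(y\Omega),\qquad
v:=\partial_\sigma\log r_a=\frac{1+3R}2-\frac{2d_a}{r_a}\le2,
\end{equation}
in the sense of distributions. Both $\Pi$ and the wave speed $v$ are determined by $\Omega$.

\subsection{The monotonicity formula}

\begin{lemma}\label{lem:monotone}
For $\sigma>0$,
\begin{equation}\label{eq:monotone}
\partial_\sigma\log\cF\ge\frac38(1-R)^2+\frac{d_a}{r_a}.
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{eq:F},
\[
\frac{\dd}{\dd t}\log\cF=\alpha_a+\alpha_b-\frac{3-R}{3+R}\,\frac{\dot r_a}{r_a}-\frac{2R}{3+R}\,\frac{\dot r_b}{r_b}.
\]
By \eqref{eq:r-dot}, the last term is at least $-\alpha_b$. Using the formula for $\dot r_a$ and dividing by $\alpha_a=\dot\sigma$, we obtain
\[
\partial_\sigma\log\cF\ge1-\frac{(3-R)(1+3R)}{2(3+R)}+\frac{3-R}{3+R}\,\frac{2d_a}{r_a}
=\frac{3(1-R)^2}{2(3+R)}+\frac{3-R}{3+R}\,\frac{2d_a}{r_a}.
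\]
Since $R\le1$, this implies \eqref{eq:monotone}.
\end{proof}

At $t=0$ we have $A_j=r_j=1$, so $\cF(0)=\frac1{16}$. Therefore
\begin{equation}\label{eq:F-bounds}
\frac1{16}\le\cF\le\frac{A_aA_b}{9r_a},\qquad\text{and in particular}\qquad r_a\le2A_a^2 .
\end{equation}

Both terms on the right of \eqref{eq:monotone} vanish for the Erd\H{o}s--R\'enyi process. It remains to show that, for $b\ge2$, their sum has a positive time average. We treat the cases $a=1$ and $a\ge2$ separately.

\subsection{Exponential growth when \texorpdfstring{$a=1$}{a=1}}

\begin{lemma}\label{lem:a-one}
If $a=1$, then $\cF\ge c\,e^{\sigma/24}$.
\end{lemma}

\begin{proof}
In this case $A_a=\chi$ and $d_a=0$. Put $I(\sigma)=\int_0^\sigma R\dd\sigma'$. By \eqref{eq:Omega},
\begin{equation}\label{eq:I}
2\log r_a=\sigma+3I .
\end{equation}
Since $b\ge2$ and $xG(t,x)\le\chi$,
\[
A_br_b=2\int_0^\infty xG^b\dd x\le2\int_0^\infty xG^2\dd x\le2A_a^2 .
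\]
Together with \eqref{eq:F-bounds}, this gives $Rr_a^2\le4A_a^3$. At any time when $R\ge\frac12$, it follows from \eqref{eq:I} that $\sigma+3I\le3\sigma+\log8$. Hence
\begin{equation}\label{eq:I-bound}
I\le\tfrac23\sigma+1 .
\end{equation}
On an interval where $R<\frac12$, the function $I-\frac23\sigma$ decreases. As $R=1$ at $\sigma=0$, the bound \eqref{eq:I-bound} holds at all times.

Now use $(1-R)^2\ge\frac23(1-R)-\frac19$ in \eqref{eq:monotone}. This gives
\[
\log(16\cF)\ge\frac38\Bigl(\frac23(\sigma-I)-\frac\sigma9\Bigr)\ge\frac\sigma{24}-\frac14 .\qedhere
\]
\end{proof}

\subsection{A Lyapunov function when \texorpdfstring{$a\ge2$}{a>=2}}

The gap $d_a$ can be very small at a given time, for instance when almost all components have the same size. We show that this cannot last. A small gap forces the profile to have almost no mass ahead of $z$, while the flux keeps depositing mass there. The first of these statements is the next lemma.

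\begin{lemma}[The gap controls the leading edge]\label{lem:gap}
If $a\ge2$ and $t>0$, then
\[
\EE(\widehat Y-z)_+\le16\,d_a .
\]
\end{lemma}

\begin{proof}
Write $\lambda(x)=G(t,x)^{a-1}$, $\lambda_0=\lambda(z)$ and $\bar\lambda=\EE\lambda(Z)>0$. By \eqref{eq:Z}, every nonnegative nondecreasing function $\phi$ satisfies
\begin{equation}\label{eq:half}
\EE\phi(Z)\ge\tfrac12\EE\phi(\widehat Y).
\end{equation}

\medskip
\noindent\textbf{Case 1}: $\bar\lambda\ge2\lambda_0$. Since $\lambda\le\lambda_0$ on $[z,\infty)$,
\[
\EE(Z_a-z)_+=\frac{\EE[(Z-z)_+\lambda(Z)]}{\bar\lambda}\le\tfrac12\EE(Z-z)_+ .
\]
By \eqref{eq:Lipschitz} and \eqref{eq:half}, we get $d_a\ge\frac12\EE(Z-z)_+\ge\frac14\EE(\widehat Y-z)_+$.

\medskip
\noindent\textbf{Case 2}: $\bar\lambda<2\lambda_0$. In particular $G(t,z)>0$. Since $\EE Z=z$,
\[
\bar\lambda\,d_a=\EE\bigl[(Z-z)(\lambda_0-\lambda(Z))\bigr].
\]
The expression inside the expectation is nonnegative. The function $\phi(x)=(x-z)_+(\lambda_0-\lambda(x))$ is nonnegative and nondecreasing. So \eqref{eq:half} gives
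\[
\bar\lambda\,d_a\ge\frac1{2A_a}\EE\bigl[Y(Y-z)(\lambda_0-\lambda(Y))\one_{\{Y>z\}}\bigr].
\]
On $\{Y>z\}$, both $Y(Y-z)$ and $\lambda_0-\lambda(Y)$ are nondecreasing functions of $Y$. Chebyshev's inequality for the conditional law of $Y$ yields
\begin{equation}\label{eq:gap-case-two}
\bar\lambda\,d_a\ge\tfrac12\,\EE(\widehat Y-z)_+\;\EE\bigl[\lambda_0-\lambda(Y)\mid Y>z\bigr].
\end{equation}

For $y\ge z$, let $S(y)=G(t,y)^a/G(t,z)^a$. This is the tail function of that conditional law. Thus $\EE[S(Y)\mid Y>z]$ is the probability that one of two independent copies strictly exceeds the other in a specified order, which is at most $\frac12$. Since $a\ge2$,
\[
\lambda(Y)/\lambda_0=S(Y)^{(a-1)/a}\le S(Y)^{1/2}\qquad\text{on }\{Y>z\}.
\]
By Jensen's inequality, $\EE[\lambda(Y)\mid Y>z]\le2^{-1/2}\lambda_0\le\frac34\lambda_0$. Substituting this in \eqref{eq:gap-case-two} and using $\bar\lambda<2\lambda_0$, we obtain $d_a\ge\frac1{16}\EE(\widehat Y-z)_+$.
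\end{proof}

We measure the leading edge of the modulated profile by
\[
\Xi(\sigma)=\int_0^\infty\bigl(y-\tfrac32\bigr)_+\Omega(\sigma,y)\dd y .
\]
The normalization of $\Omega$ gives $0\le\Xi\le\frac12$.

\begin{proposition}\label{prop:Lyapunov}
If $a\ge2$, then for $\sigma>0$,
\[
\partial_\sigma\bigl(\Xi+49\log\cF\bigr)\ge\frac1{16}.
\]
\end{proposition}

\begin{proof}
Write $r=r_a$, $d=d_a$ and $\zeta=\frac32r$. Then $\zeta-z=\frac34(1-R)r\ge0$. By \eqref{eq:Omega},
\begin{equation}\label{eq:Xi-dot}
\partial_\sigma\Xi=\frac1r\EE(Z_a-\zeta)_+-\Xi-v\int_{3/2}^\infty y\Omega\dd y .
\end{equation}

We first bound the last two terms. Recall that $\Omega$ is the density of $U\widehat Y/r$. Integrating over $U$ and using Lemma \ref{lem:gap}, we get
\[
\Xi\le\int_{3/2}^\infty y\Omega\dd y
=\frac1r\EE\frac{(\widehat Y^2-\zeta^2)_+}{2\widehat Y}
\le\frac1r\EE(\widehat Y-\zeta)_+\le\frac{16d}r .
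\]
Since $v\le2$, the last two terms of \eqref{eq:Xi-dot} together are at least $-48d/r$.

Next we bound the first term. Given $\widehat Y$, $\widehat Y'$ and the branch in \eqref{eq:Z}, the variable $Z$ is uniform on an interval of length $\widehat Y'$ or $\widehat Y$. A uniform variable on an interval of length $l$ is at mean distance at least $l/4$ from any given point. Hence
\[
\EE(Z-z)_+=\tfrac12\EE|Z-z|\ge\frac{r_a+r_b}{16}=\frac r8-\frac{(1-R)r}{16}.
\]
By \eqref{eq:Lipschitz},
\[
\EE(Z_a-\zeta)_+\ge\EE(Z-z)_+-(\zeta-z)-d\ge\frac r8-(1-R)r-d .
\]

We substitute these bounds in \eqref{eq:Xi-dot} and use $1-R\le\frac1{16}+4(1-R)^2$. The result is
\[
\part_{}\!\!\mspace{0mu}
\]
\begin{equation*}
\partial_\sigma\Xi\ge\frac1{16}-4(1-R)^2-\frac{49d}r .
\end{equation*}
Adding $49$ times \eqref{eq:monotone} proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flux}]
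Monotonicity is Lemma \ref{lem:monotone}, and we have already seen that $A_a\to\infty$. If $a=1$, the lower bound follows from Lemma \ref{lem:a-one}. If $a\ge2$, we integrate Proposition \ref{prop:Lyapunov} and use $0\le\Xi\le\frac12$. This gives $49\log(16\cF)\ge\sigma/16-\frac12$, and $49\cdot16=784$.
\end{proof}

\section{The wake of the wave}
\label{sec:wake}

In this section we bound $G$ from above, at the critical time and shortly after it.

\begin{theorem}\label{thm:wake}
There are $\beta_-\in(0,\frac1{2\kappa}]$ and $c_1>0$ such that, for all $\eps\ge0$ and $x>0$ with $\eps x\le c_1$,
\[
G(t_c+\eps,x)\le Cx^{-\beta_-}.
\]
\end{theorem}

\subsection{One step of the wave}

Put $\eta=1/(2\kappa)$. The next lemma says that if $G$ has lost no more than a small power up to the scale $L$, then it loses a fixed fraction between $L$ and $KL$.

\begin{lemma}[Mass left behind]\label{lem:step}
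There are constants $c_1>0$ and $c_2\in(0,\frac18]$, and an integer $K\ge2$ with $K^\eta\ge2$, for which the following holds. Let $T=t_c+\eps$ with $\eps\ge0$. Let $L\ge1$ be an integer and $\theta\in(0,1]$, and put $\Delta=1/(L\theta^{\kappa-1})$. Suppose that
\begin{equation}\label{eq:step-hypotheses}
\eps\le c_1\Delta,\qquad G(T,L)\le\theta,\qquad G(T,x)\le2\theta(L/x)^\eta\quad(0<x\le L).
\end{equation}
Then $G(T,KL)\le(1-c_2)\theta$.
\end{lemma}

\begin{proof}
We may assume that $G(T,2L)>\frac34\theta$, since otherwise the conclusion is immediate. Put $C_1=2^{\kappa+1}$ and $c_1=1/(16C_1^2)$. Since $G$ is nondecreasing in time and $j\eta\le\frac12$ for $j\in\{a,b\}$, the hypotheses give
\begin{equation}\label{eq:step-integrals}
\int_0^{2L}G(t,x)^j\dd x\le C_1L\theta^j\qquad(t\le T,\ j\in\{a,b\}).
\end{equation}

\medskip
\noindent\textbf{Step 1}: \emph{a time at which the front is near $L$.}
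Let $\overline G(t)=L^{-1}\int_L^{2L}G(t,x)\dd x$. Then $\overline G(0)=0$ and $\overline G(T)>\frac34\theta$. Choose $t_1<T$ with $\overline G(t_1)=\theta/2$. By \eqref{eq:truncated-one} and \eqref{eq:step-integrals},
\[
\frac{\dd}{\dd t}\overline G\le\frac{2C_1^2\theta}\Delta\qquad(t\le T).
\]
Hence $T-t_1\ge\Delta/(8C_1^2)=2c_1\Delta$, and therefore $t_c-t_1\ge c_1\Delta$.

We apply \eqref{eq:activity-bound} at time $t_1$ twice. At $x=L$ we have $G(t_1,L)\ge\theta/2$, and so
\begin{equation}\label{eq:step-time}
T-t_1\le C_2\Delta,\qquad C_2:=2^{\kappa-1}C_0+c_1 .
\end{equation}
At $x=K_0L$, where $K_0:=4^{\kappa-1}C_0/c_1$, the bound $t_c-t_1\ge c_1\Delta$ gives $G(t_1,K_0L)\le\theta/4$. Thus
\begin{equation}\label{eq:step-mass}
\sum_{L<k\le K_0L}P_k(t_1)\ge\frac\theta4 .
\end{equation}

\medskip
\noindent\textbf{Step 2}: \emph{a fixed fraction of this mass stays near $L$.}
For $t_1\le t\le T$, define
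\[
p(t)=\frac1L\exp\Bigl(\frac{\kappa C_1(T-t)}\Delta\Bigr),\qquad
m(t)=\sum_{k>L}e^{-p(t)k}P_k(t).
\]
We claim that $m$ is nondecreasing. Since $|\dot P_k|\le2k$, we may differentiate term by term. Fix $t$, and let $\phi(k)=e^{-pk}\one_{\{k>L\}}$ and $\phi(\infty)=0$. By \eqref{eq:P},
\begin{equation}\label{eq:step-test}
\sum_k\phi(k)\dot P_k=\EE\bigl[Y(\phi(Y+Y')-\phi(Y))\one_{\{Y<\infty\}}\bigr]
+\EE\bigl[Y'(\phi(Y+Y')-\phi(Y'))\one_{\{Y'<\infty\}}\bigr].
\end{equation}
In the first expectation, the event $\{Y\le L\}$ makes a nonnegative contribution. On $\{L<Y<\infty\}$ we have $\phi(Y+Y')-\phi(Y)=-\phi(Y)(1-e^{-pY'})$. Because $p\ge1/L$, \eqref{eq:step-integrals} gives
\[
\EE(1-e^{-pY'})\le\EE\min\{1,pY'\}=p\int_0^{1/p}G^b\dd x\le C_1pL\theta^b .
\]
Also, for $k>L$,
\[
\PP(Y=k)\le aG(t,k-1)^{a-1}P_k\le a\theta^{a-1}P_k .
\]
The second expectation in \eqref{eq:step-test} is handled in the same way, with $a$ and $b$ exchanged. By the independence of $Y$ and $Y'$,
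\[
\dot m\ge\Bigl(-\dot p-\frac{\kappa C_1p}\Delta\Bigr)\sum_{k>L}ke^{-pk}P_k=0 .
\]

It now follows from \eqref{eq:step-time} and \eqref{eq:step-mass} that
\[
m(T)\ge m(t_1)\ge2c_2\theta,\qquad c_2:=\tfrac18\exp\bigl(-K_0e^{\kappa C_1C_2}\bigr).
\]
On the other hand, $p(T)=1/L$, so for any $K\ge1$,
\[
m(T)\le G(T,L)-G(T,KL)+e^{-K}G(T,KL)\le\theta-G(T,KL)+e^{-K}\theta .
\]
Choose an integer $K\ge2$ with $e^{-K}\le c_2$ and $K^\eta\ge2$. Then $G(T,KL)\le(1-c_2)\theta$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{thm:wake}]
Let $T=t_c+\eps$, $L_i=K^i$ and $\theta_i=(1-c_2)^i$. We show by induction that $G(T,L_i)\le\theta_i$ as long as $\eps L_i\le c_1$. The case $i=0$ is trivial.

Suppose that $\eps L_i\le c_1$ and that the bound holds up to the index $i$. We check \eqref{eq:step-hypotheses} for $(L,\theta)=(L_i,\theta_i)$. The first condition holds because $\Delta\ge1/L_i$, and the second is the induction hypothesis. For the third, recall that $(1-c_2)^{-1}\le2\le K^\eta$. If $L_h\le x<L_{h+1}$ with $0\le h<i$, then
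\[
G(T,x)\le\theta_h\le2^{i-h}\theta_i\le2\theta_iK^{(i-h-1)\eta}\le2\theta_i(L_i/x)^\eta .
\]
If $x<1$, then $G(T,x)=1\le2^i\theta_i\le\theta_i(L_i/x)^\eta$. Lemma \ref{lem:step} now gives $G(T,L_{i+1})\le\theta_{i+1}$.

Define $\beta_-$ by $K^{-\beta_-}=1-c_2$. Then $0<\beta_-\le\eta$ and $\theta_i=L_i^{-\beta_-}$. The theorem follows because $G$ is nonincreasing in $x$ and is at most $1$.
\end{proof}

\section{Reconstruction of the giant component}
\label{sec:reconstruction}

\subsection{Return to the original variables}

We now turn the growth of $\cF$ into a lower bound for $G$ at a suitable scale. For $0\le t<t_c$, define
\begin{equation}\label{eq:activity}
\cA(t)=\sup_{0<x\le r_a(t)}xG(t,x)^{\kappa-1},\qquad
\theta(t)=\Bigl(\frac{\cA(t)}{r_a(t)}\Bigr)^{1/(\kappa-1)} .
\end{equation}
In view of Lemma \ref{lem:doubling}, $1/\cA$ is the time needed to form a giant, and $\theta$ is a lower bound for its mass, both up to constants.

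Since $G=1$ on $[0,1)$ and $r_a\ge1$, we have $1\le\cA\le r_a$. Hence $\theta\le1$ and $\cA(0)=1$. The function $\cA$ is continuous, because
\[
\cA(t)=\max_{k\ge1}\ \min\{k,r_a(t)\}\,G(t,k-1)^{\kappa-1},
\]
and only the integers $k\le r_a(t)+1$ are needed in this maximum.

\begin{proposition}\label{prop:reconstruction}
For $0\le t<t_c$,
\begin{equation}\label{eq:theta-A}
\theta\cA\ge c\,A_a^{1/800}\ge c\,r_a^{1/1600},\qquad \theta\ge c\,\cA^{-\beta_+}.
\end{equation}
In particular, $\cA(t)\to\infty$ as $t\to t_c-$. Moreover, there is $L(t)\in(0,r_a(t)]$ such that
\begin{equation}\label{eq:box}
L\,G(t,L)^{\kappa-1}\ge\cA/2,\qquad G(t,L)\ge\theta/2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $j\in\{a,b\}$. The density $G^j/A_j$ has mean $r_j/2\le r_a/2$. By Markov's inequality,
\[
A_j\le2\int_0^{r_a}G^j\dd x .
\]
Since $j\le\kappa-1$, the definition \eqref{eq:activity} gives
\[
G(t,x)^j\le\theta^j(r_a/x)^{j/(\kappa-1)}\le\theta^jr_a/x\qquad(0<x\le r_a).
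\]
Letting $x\to1-$ shows that $1\le\theta^jr_a$. Splitting the integral at $x=1$, we obtain
\[
A_j\le2\theta^jr_a(1+\log r_a).
\]
Together with \eqref{eq:F-bounds} and $\theta^{\kappa-1}r_a=\cA$, this gives
\[
\cF\le\tfrac49\,\theta\cA\,(1+\log r_a)^2 .
\]
Recall that $r_a\le2A_a^2$ and $A_a\ge1$. Theorem \ref{thm:flux} therefore gives the first chain of inequalities in \eqref{eq:theta-A}. Since $\theta\le1$ and $A_a\to\infty$, we also get $\cA\to\infty$.

Substituting $r_a=\cA\theta^{1-\kappa}$ into $(\theta\cA)^{1600}\ge c\,r_a$, we find
\[
\theta^{1599+\kappa}\ge c\,\cA^{-1599}.
\]
As $\cA\ge1$ and $1599/(1599+\kappa)\le\beta_+$, the last inequality in \eqref{eq:theta-A} follows.

Finally, choose $L\le r_a$ at which the expression in \eqref{eq:activity} is at least half of its supremum. Then $G(t,L)^{\kappa-1}\ge\cA/(2r_a)=\theta^{\kappa-1}/2$, which gives \eqref{eq:box}.
\end{proof}

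\subsection{Completion of the proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\beta_-$ be as in Theorem \ref{thm:wake}. Then $\beta_-\le1/(2\kappa)<\beta_+$. Lemma \ref{lem:subcritical} gives $0<t_c<\infty$. Theorem \ref{thm:wake} with $\eps=0$ gives
\begin{equation}\label{eq:critical-tail}
G(t,x)\le G(t_c,x)\le Cx^{-\beta_-}\qquad(t\le t_c,\ x>0).
\end{equation}
In particular, $\rho=0$ on $[0,t_c]$.

\medskip
\noindent\emph{Proof of} (i). For the upper bound, apply Theorem \ref{thm:wake} with $x=c_1/\eps$ and use $\rho\le G$.

For the lower bound, let $0<\eps\le1$. The function $\cA$ is continuous, starts at $1$ and tends to infinity. So there is $t<t_c$ with $\cA(t)=2C_0/\eps$. Apply Lemma \ref{lem:doubling} at the time $t$ and the scale $L(t)$ of \eqref{eq:box}. Since $\rho$ is nondecreasing,
\[
\rho(t_c+\eps)\ge\rho\Bigl(t+\frac{2C_0}{\cA(t)}\Bigr)\ge\frac{\theta(t)}4\ge c\,\cA(t)^{-\beta_+}\ge c\,\eps^{\beta_+}.
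\]

\medskip
\noindent\emph{Proof of} (ii). Let $t=t_c-\eps$. By \eqref{eq:critical-tail},
\[
A_b\le\int_0^\infty G^2\dd x\le\int_0^\chi G\dd x+G(t,\chi)\,\chi\le C\chi^{1-\beta_-}.
\]
Since $A_a\le\chi$, \eqref{eq:chi-dot} gives $\dot\chi\le C\chi^{2-\beta_-}$ on $[0,t_c)$. We integrate this from $t$ to $t_c$, where $\chi$ diverges. The result is $\chi(t)^{-(1-\beta_-)}\le C\eps$, which is the lower bound.

For the upper bound, $A_a$ is nondecreasing, so \eqref{eq:chi-dot} gives $\chi\le1+2t_cA_a^2\le CA_a^2$. By \eqref{eq:theta-A} and \eqref{eq:activity-bound},
\[
A_a^{1/800}\le C\cA\le C/\eps .
\]
Hence $\chi(t)\le C\eps^{-1600}$.

\medskip
\noindent\emph{Proof of} (iii). The upper bound is \eqref{eq:critical-tail}. For the second assertion, let $t\to t_c-$ and take $L=L(t)$ as in \eqref{eq:box}. Then $L\ge\cA/2\to\infty$. By \eqref{eq:box} and \eqref{eq:theta-A},
\[
L\,G(t_c,L)^\kappa\ge L\,G(t,L)^\kappa\ge\frac{\theta\cA}4\ge c\,r_a^{1/1600}\ge c\,L^{1/1600}.
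\]
The right-hand side tends to infinity, which proves (iii).
\end{proof}

\end{document}
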